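\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\A}{\mathcal{A}}
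\newcommand{\abs}[1]{\left|#1\right|}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\OS}{OS}

\begin{document}

\title[Formality in positive characteristic]{Formality in positive characteristic,
binomial cochains, right-angled Artin groups, and hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 16E45, 32S22, 55P62. Secondary 17B50, 20F36, 32J27, 52C35}

\keywords{Cochain algebras, formality, binomial operations, toric complexes,
right-angled Artin groups, K\"ahler manifolds, hyperplane arrangements}

\begin{abstract}
We show that if the cochain algebra of a finite complex is formal over a field of
characteristic $p>0$, then the subalgebra of cohomology generated in degree one
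is an exterior Stanley--Reisner ring. Likewise, a finitely generated group is
$1$-formal over such a field if and only if its completed group algebra is that of
a right-angled Artin group. For $p=2$, both statements assume that the first
homology group has no $2$-torsion. The proof uses the binomial operations on
$1$-cochains to produce a large torus of automorphisms of the cohomology ring.
We then solve the formality problem for complex hyperplane arrangements over
the integers and over every field of positive characteristic. The complement is formal
exactly when it has the homotopy type of a subcomplex of a torus, and this happens
exactly when the connected flats are subtrees of a single tree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sect:intro}

\subsection{Formality and coefficients}
\label{intro:formal}

A space is formal over a ring if its cochain algebra is quasi-isomorphic to its
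cohomology ring. Over $\Q$, two large classes of spaces have this property:
compact K\"ahler manifolds, by Deligne, Griffiths, Morgan, and Sullivan \cite{DGMS},
and complements of complex hyperplane arrangements, by Brieskorn \cite{Brieskorn}.
Much of what is known about the fundamental groups of these spaces rests on their
formality; see for instance Dimca, Papadima, and Suciu \cite{DPS}.

Over $\Z$ and over $\F_p$ the picture has been far less complete.
Ekedahl \cite{Ekedahl} found smooth projective varieties with non-vanishing Massey
products mod $p$, and Matei \cite{Matei} found such products for certain complex
reflection arrangements when $p$ is odd. Salvatore \cite{Salvatore} proved that the
configuration space of four or more points in the plane is not formal over $\F_2$.
In the other direction, Cirici and Horel \cite{CH22, CH26} use weights in \'etale
cohomology to obtain partial formality results whose range grows with $p$, and
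P\'al and Quick \cite{PQ1, PQ2} analyze the first obstruction to formality for
Demushkin groups.

Porter and Suciu \cite{PS22} isolated the structure which sets integral and
mod $p$ cochains apart in degree one, namely the cup-one product and the
binomial operations. They used it to refine Massey products, and later to build
$1$-minimal models \cite{PS23, PS26}. Here we use the same operations to decide
which groups are $1$-formal in positive characteristic, and which arrangement
complements are formal. In both cases, the known formal examples built from
coordinate subtori turn out to account for everything.

\subsection{Binomial cochains and Jacobian matrices}
\label{intro:jacobian}

After setting up notation in section \ref{sect:formal}, we start in
section \ref{sect:twist} from the formula of \cite[Theorem 6.13]{PS22} for the
differential of the binomials $\zeta_I(\ba)$ in integral $1$-cocycles $a_1,\dots,a_n$.
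That formula says that the series
\begin{equation}
\label{eq:intro-alpha}
\alpha=\sum_{I\ne 0}\zeta_I(\ba)\,x^I
\end{equation}
satisfies $d\alpha+\alpha^2=0$. If the space is formal, then $\alpha$ can be
transported to a series $y=(y_1,\dots,y_n)$ with coefficients in $H^1$. We show in
Proposition \ref{prop:jacobian} that the logarithmic Jacobian matrix
\begin{equation}
\label{eq:intro-jac}
J(y)=\Big((1+x_j)\,\frac{\partial y_i}{\partial x_j}\Big)_{i,j}
\end{equation}
extends to an automorphism of the cohomology ring with power series coefficients.

In characteristic $0$ this imposes no condition, since $y_i=\log(1+x_i)$ gives the
identity matrix. In characteristic $p$ there is no logarithm. We prove in
Theorem \ref{thm:torus} that a smooth subgroup of $\GL_n$ over $\F_p$ which
contains the scalars and a matrix of the form \eqref{eq:intro-jac} must contain a
split maximal torus of $\GL_n$.

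\subsection{Formal spaces and $1$-formal groups}
\label{intro:structure}

Our main result, Theorem \ref{thm:main}, combines these two facts. Let $X$ be a
finite complex which is formal over a field of characteristic $p$. If $p=2$, assume
that $H_1(X;\Z)$ has no $2$-torsion. Then \emph{$H^1(X;\F_p)$ has a basis for which
every invertible diagonal matrix over $\overline{\F}_p$ extends to an automorphism of
$H^*(X;\overline{\F}_p)$}. In particular, all relations among the classes of degree
one are generated by monomials, and all resonance varieties are unions of coordinate
subspaces. There are versions for partial formality and for integer coefficients.

Every system of monomial relations occurs for a toric complex, that is, for a
subcomplex of a torus, and toric complexes are formal. The obstruction therefore leads
to a classification. We show in Theorem \ref{thm:groups} that, with the same proviso
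at $p=2$, \emph{a finitely generated group $G$ is $1$-formal over $\F_p$ if and only if
$\F_p[[G]]\cong \F_p[[G_\Gamma]]$ for a right-angled Artin group $G_\Gamma$}.

The theorem of \cite{DGMS} thus fails in positive characteristic in a systematic way.
A Riemann surface of genus at least two is not formal over any $\F_p$
(Corollary \ref{cor:manifold}). A compact K\"ahler manifold for which the cup product
$\bigwedge^2H^1\to H^2$ is not injective over $\Q$ fails to be $1$-formal over $\F_p$
for all but finitely many $p$ (Theorem \ref{thm:kahler}).

\subsection{Hyperplane arrangements}
\label{intro:arr}

In section \ref{sect:arr} we turn to the complement $M$ of a central arrangement
$\A$ in $\C^{\ell}$. We call $\A$ \emph{arboreal} if there is a tree with vertex set
$\A$ in which every connected flat spans a subtree. We prove in
Theorem \ref{thm:arr} that the following conditions are equivalent.
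\begin{enumerate}[label=(\roman*)]
\item $M$ is formal over $\Z$.
\item $M$ is formal over some field of positive characteristic.
\item $\A$ is arboreal.
\item $M$ is homotopy equivalent to a toric complex.
\end{enumerate}
So formality is combinatorially determined, and does not depend on the prime.
The same theorem decides $q$-formality for each $q$, in terms of the flats of rank
at most $q+1$. For $q=1$, it shows that an arrangement group is $1$-formal over
$\Z$ or over $\F_p$ precisely when it is a direct product of free groups.

The implication from (iii) to (iv) is proved by a separate geometric argument. It
extends Hattori's theorem on generic arrangements \cite{Hattori}, as well as
Fan's theorem on line arrangements whose graph of multiple points has no
cycles \cite{Fan}.

\section{Formality and toric complexes}
\label{sect:formal}

This section fixes terminology and describes the basic formal examples.
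The coefficient ring $\kk$ is either $\Z$ or a field. Differential graded algebras
(dgas) are associative and unital. Spaces whose formality is discussed are connected
and have the homotopy type of CW-complexes.

\subsection{Partial formality}
\label{subsec:partial}

Let $1\le q\le\infty$. As in \cite{PS22}, a dga map is a
\emph{$q$-quasi-isomorphism} if it induces an isomorphism on $H^i$ for $i\le q$ and
a monomorphism on $H^{q+1}$. Equivalently, its mapping cone has no cohomology in
degrees at most $q$. Dgas joined by a zig-zag of such maps are \emph{$q$-equivalent}.

\begin{definition}
\label{def:formal}
A space $X$ is \emph{$q$-formal over $\kk$} if the singular cochain algebra
$C^*(X;\kk)$ is $q$-equivalent to $H^*(X;\kk)$ with zero differential. It is
\emph{formal} if this holds for $q=\infty$. A group $G$ is $1$-formal if $K(G,1)$ is.
\end{definition}

For a graded algebra $H$, let $H^{[q]}$ be the subalgebra of $H/H^{>q+1}$
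generated by $H^{\le q}$, and put $H^{[\infty]}=H$. A $q$-quasi-isomorphism
$A\to B$ induces an isomorphism $H(A)^{[q]}\to H(B)^{[q]}$. The maps
$H\to H/H^{>q+1}\leftarrow H^{[q]}$ are $q$-quasi-isomorphisms. Hence
$q$-formality depends only on the $q$-equivalence class of a dga. In particular,
a space is $1$-formal if and only if its fundamental group is.

We call $X$ \emph{$q$-finite} if it is homotopy equivalent to a CW-complex with
finite $q$-skeleton, or to a finite complex when $q=\infty$. In that case
$H^*(X;\kk)^{[q]}$ is a finitely generated $\kk$-module.

\subsection{Toric complexes}
\label{subsec:toric}

For $\sigma\subseteq\{1,\dots,n\}$, let $T^\sigma\subseteq (S^1)^n$ be the subtorus
on which the coordinates outside $\sigma$ equal $1$. The \emph{toric complex}
of a simplicial complex $K$ with vertices $1,\dots,n$ is
$T_K=\bigcup_{\sigma\in K}T^\sigma$. Its fundamental group is the right-angled Artin
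group $G_\Gamma$ of the $1$-skeleton $\Gamma$ of $K$. Its cohomology is the exterior
Stanley--Reisner ring
\begin{equation}
\label{eq:sr}
\kk\langle K\rangle=\bigwedge(e_1,\dots,e_n)\big/(e_\sigma : \sigma\notin K),
\end{equation}
where $e_\sigma$ is the product of the $e_i$ with $i\in\sigma$; see \cite{PaS}.
The next lemma is well known.

\begin{lemma}
\label{lem:toric}
Toric complexes are formal over $\Z$ and over every field.
\end{lemma}

\begin{proof}
Take $S^1$ to be the simplicial set $\Delta^1/\partial\Delta^1$, and write $N_*$ for
normalized integral chains. The differential of $N_*(S^1)$ is zero. The shuffle map
$N_*(S^1)^{\otimes n}\to N_*((S^1)^n)$ is a map of differential graded
coalgebras \cite{EM}. It carries the subcoalgebra spanned by the basis tensors indexed
by the faces of $K$ into $N_*(T_K)$, and it sends the tensor indexed by $\sigma$ to
the fundamental cycle of $T^\sigma$. These cycles give a basis of $H_*(T_K;\Z)$.
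Dualizing yields a quasi-isomorphism of dgas $N^*(T_K;\kk)\to\kk\langle K\rangle$.
\end{proof}

\section{Twisting by binomial cochains}
\label{sect:twist}

In this section we attach to a formal space a family of automorphisms of its
cohomology ring. We write
\begin{equation}
\label{eq:notation}
R=\kk[[x_1,\dots,x_n]],\quad \fm=(x_1,\dots,x_n),\quad
t_j=1+x_j,\quad D_j=t_j\frac{\partial}{\partial x_j}.
\end{equation}

\subsection{Twisting elements}
\label{subsec:twisting}

For a dga $A$, let $A[[x]]$ be the dga of power series in $x_1,\dots,x_n$ with
coefficients in $A$. A \emph{twisting element} of $A$ is a series
$\alpha\in\fm A^1[[x]]$ with $d\alpha+\alpha^2=0$. Its terms of order one define a class
in $H^1(A)\otimes\fm/\fm^2$, called its \emph{linear part}. We denote by $A_\alpha$ the
$R$-algebra $A[[x]]$ with the differential
\begin{equation}
\label{eq:twisted}
d_\alpha u=du+\alpha u-(-1)^{\abs{u}}u\alpha .
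\end{equation}
Applying $D_j$ to $d\alpha+\alpha^2=0$ shows that $D_j\alpha$ is a cocycle in $A_\alpha$.

An element $g\in 1+\fm A^0[[x]]$ acts on twisting elements by the gauge transformation
$g\cdot\alpha=g\alpha g^{-1}-(dg)g^{-1}$, which preserves linear parts.
Conjugation by $g$ is a dga isomorphism $A_\alpha\to A_{g\cdot\alpha}$. It takes
$[D_j\alpha]$ to $[D_j(g\cdot\alpha)]$, because
\begin{equation}
\label{eq:gauge}
D_j(g\cdot\alpha)=g(D_j\alpha)g^{-1}-d_{g\cdot\alpha}\big((D_jg)g^{-1}\big).
\end{equation}

We need the following associative form of the invariance theorem of Goldman and
Millson \cite{GM}.

\begin{lemma}
\label{lem:gm}
Let $f\colon A\to B$ be a $q$-quasi-isomorphism.
\begin{enumerate}
\item \label{gm1} For each twisting element $\alpha$ of $A$, the map
$f\colon A_\alpha\to B_{f(\alpha)}$ is a $q$-quasi-isomorphism.
\item \label{gm2} Each twisting element of $B$ is gauge equivalent to $f(\alpha)$,
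for some twisting element $\alpha$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{gm1} Consider a cocycle of degree at most $q$ in the cone of the twisted map.
Its coefficients of lowest order are cocycles in the cone of $f$, hence coboundaries.
Subtracting a twisted coboundary therefore raises the order. Repeating this step gives
a convergent series whose coboundary is the given cocycle.

\eqref{gm2} Let $\beta$ be a twisting element of $B$. Suppose
$\alpha\in\fm A^1[[x]]$ is such that $F=d\alpha+\alpha^2$ and $f(\alpha)-\beta$ both
vanish modulo $\fm^r$. For $r=1$ we may take $\alpha=0$. Let $u$ and $v$ be the parts
of order $r$ of these two series. From $dF=F\alpha-\alpha F$ we get $du=0$, and from
$d\beta+\beta^2=0$ we get $f(u)=dv$.

Since $f$ is injective on $H^2$, we have $u=dw$. Since $f$ is surjective on $H^1$, we
have $v-f(w)=f(z)+db$, where $z$ is a cocycle. Here $w$, $z$, $b$ are homogeneous of
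order $r$. Replacing $\alpha$ by $\alpha-w-z$ and $\beta$ by $(1-b)\cdot\beta$ gives
the same situation with $r+1$ in place of $r$. The corrections and the gauge
transformations converge $\fm$-adically.
\end{proof}

Applying the lemma and formula \eqref{eq:gauge} along a zig-zag, we obtain the
following.

\begin{corollary}
\label{cor:transport}
Suppose $A$ and $B$ are $q$-equivalent, and let $\alpha$ be a twisting element of $A$.
There are a twisting element $\beta$ of $B$ and an isomorphism of graded
$R$-algebras $H(A_\alpha)^{[q]}\to H(B_\beta)^{[q]}$ taking $[D_j\alpha]$ to
$[D_j\beta]$ for all $j$. The linear parts of $\alpha$ and $\beta$ correspond under
the isomorphism $H^1(A)\cong H^1(B)$ given by the zig-zag.
\end{corollary}

\begin{remark}
\label{rem:noncomm}
Let $\kk$ be a field, and let $(\Lambda,\fm)$ be a complete local $\kk$-algebra with
residue field $\kk$ and $\dim\fm/\fm^2<\infty$. Twisting elements with coefficients in
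$\Lambda$ are defined by using $\varprojlim A\otimes\Lambda/\fm^r$ in place of
$A[[x]]$. The proof of Lemma \ref{lem:gm}\eqref{gm2} does not use commutativity of the
coefficients. So these twisting elements can also be transported along a
$1$-equivalence, with their linear parts.
\end{remark}

\subsection{The binomial twisting element}
\label{subsec:binomial}

Now let $A=C^*(X;\kk)$. For a singular simplex $s$, write $s_{ij}$ for its edge from
vertex $i$ to vertex $j$. Given $\alpha\in\fm A^1[[x]]$, put $\chi(e)=1+\alpha(e)$ for
each $1$-simplex $e$. On a $2$-simplex we have
\begin{equation}
\label{eq:mc}
(d\alpha+\alpha^2)(s)=\chi(s_{01})\chi(s_{12})-\chi(s_{02}).
\end{equation}
Thus $\alpha$ is a twisting element exactly when $\chi$ is a cocycle with values in
the multiplicative group $1+\fm$.

For integral $1$-cocycles $a_1,\dots,a_n$, we take
\begin{equation}
\label{eq:chi}
\chi(e)=t_1^{a_1(e)}\cdots t_n^{a_n(e)} .
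\end{equation}
The coefficient of $x^I$ in $\chi$ is the cochain
$\zeta_I(\ba)=\binom{a_1}{i_1}\cup_1\cdots\cup_1\binom{a_n}{i_n}$ of \cite{PS22}.
So $\alpha=\chi-1$ is the series \eqref{eq:intro-alpha}.

\begin{lemma}
\label{lem:untwist}
For this twisting element, there is an isomorphism of $R$-dgas
$\tau\colon A[[x]]\to A_\alpha$ such that $\tau(a_j)=D_j\alpha$ for all $j$.
\end{lemma}

\begin{proof}
Let $\tau$ be the identity in degree $0$. In degree $r\ge 1$, set
$(\tau u)(s)=\chi(s_{0r})\,u(s)$. In degree one this reads $\tau u=u+\alpha\cup_1u$.
The map $\tau$ is bijective. It preserves cup products, since
$\chi(s_{0r})=\chi(s_{0i})\chi(s_{ir})$ for $0<i<r$. For $w$ of degree $r$,
formula \eqref{eq:twisted} gives
\[
(d_\alpha w)(s)=\chi(s_{01})w(d_0s)+\sum_{i=1}^{r}(-1)^iw(d_is)
+(-1)^{r+1}w(d_{r+1}s)\chi(s_{r,r+1}).
\]
If $w=\tau u$, each term on the right is $\chi(s_{0,r+1})$ times the corresponding
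term of $(du)(s)$. Hence $d_\alpha\tau=\tau d$. Finally,
$(D_j\alpha)(e)=a_j(e)\chi(e)=(\tau a_j)(e)$.
\end{proof}

\subsection{Automorphisms from formality}
\label{subsec:aut}

We first check that, at odd primes, $1$-formality forces all classes of degree one to
come from integral classes.

\begin{lemma}
\label{lem:torsion}
If $X$ is $1$-finite and $1$-formal over a field $\kk$ of odd characteristic $p$, then
$H_1(X;\Z)$ has no $p$-torsion.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be a basis of $H^1(X;\kk)$. As $p$ is odd, $\sum x_ie_i$ is a
twisting element of $(H^*(X;\kk),0)$. By Corollary \ref{cor:transport} and
\eqref{eq:mc}, there is a homomorphism $H_1(X;\Z)\to 1+\fm$ whose coefficients of order
one form a basis of $H^1(X;\kk)$. The group $1+\fm$ has no $p$-torsion. Hence every
homomorphism $H_1(X;\Z)\to\kk$ vanishes on the $p$-primary torsion subgroup. That
subgroup is a finite direct summand, so it is zero.
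\end{proof}

\begin{proposition}
\label{prop:jacobian}
Let $X$ be $q$-finite and $q$-formal over $\kk$, and put $H=H^*(X;\kk)$. Suppose that
$H^1$ has a basis $e_1,\dots,e_n$ consisting of images of integral classes. Then there
are an element $y\in H^1\otimes R$ and an automorphism $\Phi$ of the graded
$R$-algebra $H^{[q]}\otimes R$ such that $\Phi(e_j)=D_jy$ for all $j$.
\end{proposition}

\begin{proof}
Represent $e_j$ by an integral cocycle $a_j$, and define $\alpha$ by \eqref{eq:chi}.
Since $X$ is $q$-finite, we have $H[[x]]^{[q]}=H^{[q]}\otimes R$.
Lemma \ref{lem:untwist} gives an isomorphism $H^{[q]}\otimes R\to H(A_\alpha)^{[q]}$
which takes $e_j$ to $[D_j\alpha]$.

Use Corollary \ref{cor:transport} to transport $\alpha$ to a twisting element $y$ of
$(H,0)$. The algebra $H$ is graded-commutative, so $d_y=0$. We thus get an isomorphism
$H(A_\alpha)^{[q]}\to H^{[q]}\otimes R$ which takes $[D_j\alpha]$ to $D_jy$. Let $\Phi$
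be the composite.
\end{proof}

\section{Logarithmic Jacobians in characteristic $p$}
\label{sect:jacobian}

This section is purely algebraic. Let $k$ be an algebraically closed field of
characteristic $p>0$, and use the notation \eqref{eq:notation} over $k$. Let $V=k^n$,
with standard basis $e_1,\dots,e_n$. For $\xi\in V\otimes R$, let
$J(\xi)\in\End(V)\otimes R$ be the matrix with $J(\xi)e_j=D_j\xi$. Our goal is the
following result.

\begin{theorem}
\label{thm:torus}
Let $\bG\subseteq\GL_n$ be a smooth closed subgroup, defined over $\F_p$ and containing
the scalars. Suppose $J(y)\in\bG(R)$ for some $y\in V\otimes R$. Then $\bG$ contains
the full diagonal torus with respect to some basis of $\F_p^n$.
\end{theorem}

\subsection{Operators of rank one}
\label{subsec:rank-one}

Put $R_0=k[[x_1^p,\dots,x_n^p]]$. Then
\begin{equation}
\label{eq:fourier}
R=\bigoplus_{m\in\{0,\dots,p-1\}^n}R_0\,t^m ,
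\end{equation}
and $D_j$ acts on the summand indexed by $m$ as multiplication by $m_j$. In particular,
$R_0$ is the common kernel of the $D_j$, and the projections onto the summands are
polynomials in the $D_j$.

We regard each $m$ as a linear form on $V$, defined over $\F_p$. For a vector $v$ and a
linear form $f$, we write $v\otimes f$ for the operator $u\mapsto f(u)v$. If
$\xi=\sum t^m\xi_m$ with $\xi_m\in V\otimes R_0$, then
\begin{equation}
\label{eq:jac-fourier}
J(\xi)=\sum_m t^m\,\xi_m\otimes m .
\end{equation}

Let $\fg\subseteq\gl(V)$ be the Lie algebra of $\bG$ over $k$. Let $\fr\subseteq\fg$ be
the span of those elements of $\fg$ which have the form $v\otimes m$, with $v\in V$ and
$m$ as above. Put
\[
Q=J(y),\qquad \Theta_j=Q^{-1}D_jQ .
\]
Applying the ring map $1+\epsilon D_j\colon R\to R[\epsilon]/(\epsilon^2)$ to
$Q\in\bG(R)$ shows that $\Theta_j\in\fg\otimes R$.

\begin{lemma}
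\label{lem:span}
Each $\Theta_j$ lies in $\fr\otimes R$, and the identity matrix lies in $\fr$.
\end{lemma}

\begin{proof}
If $J(\xi)\in\fg\otimes R$, then each $\xi_m\otimes m$ lies in $\fg\otimes R_0$, by
\eqref{eq:fourier} and \eqref{eq:jac-fourier}. Hence $J(\xi)\in\fr\otimes R$.

For $u=\sum u_je_j\in V\otimes R$, put $\Theta(u)=\sum u_j\Theta_j$. The vector
$\Theta_je_i=Q^{-1}D_jD_iy$ is symmetric in $i$ and $j$, so $\Theta_ju=\Theta(u)e_j$.
Differentiating $Q^{-1}\eta$, for $\eta\in V\otimes R$, we find
\begin{equation}
\label{eq:jac-inverse}
J(Q^{-1}\eta)=Q^{-1}J(\eta)-\Theta(Q^{-1}\eta).
\end{equation}
For $\eta\in V$, the right side equals $-\Theta(Q^{-1}\eta)$. It lies in
$\fg\otimes R$, and therefore in $\fr\otimes R$. The vectors $Q^{-1}\eta$ generate
$V\otimes R$, which proves the first claim. For $\eta=y$, the right side equals
$1-\Theta(Q^{-1}y)$. This too lies in $\fg\otimes R$, and therefore in $\fr\otimes R$.
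The second claim follows.
\end{proof}

The last step in the next proof is a form of the fact that the Cartier operator
vanishes on exact differential forms.

\begin{lemma}
\label{lem:trace}
Let $U'\subsetneq U$ be $\fg$-stable subspaces of $V$. Then $\fg$ contains an operator
of rank one whose trace on $W=U/U'$ is nonzero.
\end{lemma}

\begin{proof}
Suppose not. Then $\tr(\Theta_j|_W)=0$ for all $j$, by Lemma \ref{lem:span}.

Choose $u_1,\dots,u_r\in U$ lifting a basis of $W$. Let $P\subseteq V^*\otimes R$ be
the $R$-module of forms which vanish on $QU'$. Since $D_j(Qu)=Q\Theta_ju$, the module
$P$ is stable under the $D_j$. It is therefore the sum of its components in the
decomposition \eqref{eq:fourier}. The $t^m$ are units, so $P$ is generated by forms
with coefficients in $R_0$. As $Q$ is invertible, we can find
$\lambda_1,\dots,\lambda_r$ among these forms such that the matrix
$N=(\lambda_a(Qu_b))_{a,b}$ has determinant $\delta\ne 0$.

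We have $D_jN=N\cdot\Theta_j|_W$, and so $D_j\delta=\delta\tr(\Theta_j|_W)=0$. Thus
$\delta\in R_0$. On the other hand, write $\lambda_a(y)=\sum_m z_{a,m}t^m$ with
$z_{a,m}\in R_0$. By \eqref{eq:jac-fourier}, we have
$\lambda_a(Qu_b)=\sum_m z_{a,m}t^m\,m(u_b)$. Expanding the determinant gives
\[
\delta=\sum_{m^1,\dots,m^r}z_{1,m^1}\cdots z_{r,m^r}\;t^{m^1+\dots+m^r}\,
\det\big(m^a(u_b)\big)_{a,b}.
\]
Only the terms with $m^1+\dots+m^r\equiv 0\pmod p$ contribute to the component of
$\delta$ in $R_0$. In those terms the rows of the matrix $(m^a(u_b))$ add up to zero.
Hence $\delta=0$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:rational}
Every $\fg$-stable subspace $U\subseteq V$ is defined over $\F_p$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:span}, we can write $1=\sum_m v_m\otimes m$ with all terms in $\fg$.
If a linear form $\lambda$ vanishes on $U$, then so does each form
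$\lambda\circ(v_m\otimes m)=\lambda(v_m)\,m$, and $\lambda$ is the sum of these. So the
annihilator of $U$ is spanned by forms defined over $\F_p$.
\end{proof}

\subsection{Prescribing eigenvalues}
\label{subsec:eigen}

The next lemma uses only Lemma \ref{lem:trace} and the fact that $\fg$ is closed under
$p$-th powers.

\begin{lemma}
\label{lem:eigen}
Any $n$ elements of $k$ occur as the eigenvalues of some element of $\fg$.
\end{lemma}

\begin{proof}
Fix a composition series of the $\fg$-module $V$, and let $W$ be one of its factors.
Let $\fh$ be the image of $\fg$ in $\gl(W)$. Let $\fn\subseteq\fh$ be the image of the
set of elements of $\fg$ which act as zero on all the other factors. Then $\fn$ is an
ideal of $\fh$, closed under $p$-th powers. It suffices to show that $\fn$ contains
elements with arbitrarily prescribed eigenvalues.

An operator of rank one acts nontrivially on at most one factor. By
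Lemma \ref{lem:trace}, the ideal $\fn$ thus contains an idempotent $e=w_0\otimes f_0$,
with $f_0(w_0)=1$. Write $W=kw_0\oplus W'$, where $W'=\ker f_0$, and identify $W'^*$
with the space of forms vanishing on $w_0$. For $(w,f)\in W'\times W'^*$, put
\[
\nu(w,f)=w\otimes f_0+w_0\otimes f,\qquad
L=\{(w,f) : \nu(w,f)\in\fn\}.
\]

For $h\in\fh$, the off-diagonal part of $h$ is $[e,[e,h]]$, which lies in $\nu(L)$.
The block-diagonal part of $h$ then lies in $\fh$, and bracketing with it preserves
$\nu(L)$. It follows that the sum of $kw_0$ and the projection of $L$ to $W'$ is
$\fh$-stable. Since $W$ is irreducible, $L$ projects onto $W'$. The same argument
applied to $W^*$ shows that $L$ projects onto $W'^*$.

Suppose $p$ is odd. From $[e,\nu(w,f)]=\nu(-w,f)$ we get $L=W'\times W'^*$. From
$[\nu(w,0),\nu(0,f)]=w\otimes f-f(w)e$ we then get $\fn=\gl(W)$, as needed.

Suppose $p=2$. We have $\nu(w,f)^2=w\otimes f+f(w)e$. Hence
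\[
(cw_0+w)\otimes(cf_0+f)=c^2e+c\,\nu(w,f)+w\otimes f\in\fn
\]
for all $c\in k$ and $(w,f)\in L$. A generic subspace of $L$ of dimension $\dim W'$
is the graph of an isomorphism $W'\to W'^*$. Extending it by $w_0\mapsto f_0$, we
obtain a nondegenerate bilinear form $b$ on $W$ such that $b(w_0,w_0)=1$ and
$v\otimes b(v,-)\in\fn$ for all $v\in W$.

We claim that a nondegenerate, non-alternating form admits a basis $v_1,\dots,v_r$
with $b(v_i,v_i)\ne0$ and $b(v_i,v_j)=0$ for $i<j$. This is clear for $r=1$. The
quadric $b(v,v)=0$ contains at most two hyperplanes. So for $r\ge2$ a generic vector
$v_1$ has $b(v_1,v_1)\neq0$, and $b$ is non-alternating on the kernel of $b(v_1,-)$.
The form is nondegenerate on that kernel, and the claim follows by induction.

In such a basis the operators $v_i\otimes b(v_i,-)$ are simultaneously triangular. The
$i$-th of them has a single nonzero diagonal entry, in position $i$. Their linear
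combinations have arbitrary eigenvalues.
\end{proof}

\subsection{Maximal tori}
\label{subsec:tori}

We now pass from the Lie algebra to the group. We use the fact that a semisimple
element of the Lie algebra of a smooth affine group over $k$ is tangent to a torus of
that group \cite[Proposition 11.8]{Borel}.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
By Lemma \ref{lem:eigen}, some $h\in\fg$ has $n$ eigenvalues which are linearly
independent over $\F_p$. Then $h$ is semisimple, hence tangent to a torus
$S\subseteq\bG_k$. The eigenvalues are the numbers $d\mu_i(h)$, where
$\mu_1,\dots,\mu_n$ are the weights of $S$ on $V$. These weights are therefore
independent modulo $p$, and so $\dim S=n$. Thus $S$ is a maximal torus of $\GL(V)$.
It remains to find such a torus which is diagonal in a basis of $\F_p^n$.

The Lie algebra $\fg$ is stable under conjugation by $S$. In a basis of weight vectors,
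it is thus spanned by the diagonal matrices and some elementary matrices $E_{ij}$. Since
$[E_{ij},E_{jl}]=E_{il}$ for distinct $i,j,l$, it is an associative subalgebra of
$\End(V)$. Write $\fg=\fg_0\otimes k$, with $\fg_0\subseteq\End(\F_p^n)$.

By Lemma \ref{lem:rational}, a composition series of $V$ is defined over $\F_p$. The
corresponding factors $W_1,\dots,W_s$ of $\F_p^n$ are absolutely simple
$\fg_0$-modules. They are pairwise non-isomorphic, because each idempotent $E_{ii}$
acts nontrivially on just one factor. By Wedderburn's theorem, the map
$\fg_0\to\prod_i\End(W_i)$ is surjective, and its kernel is nilpotent. Lifting
idempotents gives $n$ nonzero orthogonal idempotents in $\fg_0$. Hence $\fg$ contains
all diagonal matrices with respect to some basis of $\F_p^n$.

Choose such a matrix with distinct eigenvalues in $k$. It is tangent to a maximal torus
of $\bG_k$. This torus has dimension $n$ and commutes with the chosen matrix, so it is
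the diagonal torus.
\end{proof}

\section{Formal spaces and $1$-formal groups}
\label{sect:structure}

We now prove the main theorem, and apply it to groups and to closed manifolds.

\subsection{The cohomology ring of a formal space}
\label{subsec:main}

Fix a prime $p$, and let $1\le q\le\infty$.

\begin{theorem}
\label{thm:main}
Let $X$ be a $q$-finite space, and assume one of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \label{main-a} $X$ is $q$-formal over a field of characteristic $p$, and, if
$p=2$, the group $H_1(X;\Z)$ has no $2$-torsion. Put $B=H^*(X;\F_p)^{[q]}$.
\item \label{main-b} $X$ is $q$-formal over $\Z$. Put $B=H^*(X;\Z)^{[q]}\otimes\F_p$.
\end{enumerate}
Then $B^1$ has a basis $e_1,\dots,e_n$ with the following properties.
\begin{enumerate}
\item \label{main1} For all $c_1,\dots,c_n\in\overline{\F}_p^{\times}$, the assignment
$e_i\mapsto c_ie_i$ extends to an automorphism of the graded algebra
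$B\otimes\overline{\F}_p$.
\item \label{main2} For each $r\le q+1$, the kernel of the product map
$\bigwedge^rB^1\to B^r$ is spanned by monomials in the $e_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kk$ be the ring over which $X$ is $q$-formal. In case \ref{main-a}, the group
$H_1(X;\Z)$ has no $p$-torsion, by hypothesis or by Lemma \ref{lem:torsion}. So in both
cases a basis of $H^1(X;\Z)$ gives bases of $H^1(X;\kk)$ and of $B^1$. Integral classes
of degree one have square zero, and hence the maps in \eqref{main2} are defined.

The automorphisms of the finite-dimensional graded algebra $B$ form an affine group
scheme of finite type over $\F_p$. Its reduced subscheme $\widetilde{\bG}$ is a smooth
group. Let $\bG$ be the image of $\widetilde{\bG}$ in $\GL(B^1)=\GL_n$. This is a smooth
closed subgroup. It contains the scalars, because $B$ is graded.

Choose a ring map from $\kk$ to an algebraically closed field $k$ of characteristic $p$.
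Extending scalars in Proposition \ref{prop:jacobian}, we get an automorphism of
$B\otimes k[[x]]$ whose matrix in degree one has the form $J(y)$. The ring $k[[x]]$ is
reduced, so this automorphism is a point of $\widetilde{\bG}$. Hence
$J(y)\in\bG(k[[x]])$. Theorem \ref{thm:torus} now gives \eqref{main1}, since
$\widetilde{\bG}\to\bG$ is surjective on $\overline{\F}_p$-points.

By \eqref{main1}, the kernel in \eqref{main2} is stable under the diagonal torus. The
monomials in $\bigwedge^rB^1$ have distinct weights, so this kernel is spanned by
monomials.
\end{proof}

Recall that the resonance varieties of a graded algebra $H$ are the closed sets
$\mathcal{R}^i_s=\{a\in H^1:\dim H^i(H,a)\ge s\}$, where the differential is
multiplication by $a$. For $i\le q$ they depend only on $H^{[q]}$. A closed subset of
affine space which is stable under the diagonal torus is a union of coordinate
subspaces. This gives the next corollary, which should be compared with the linearity
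theorem of \cite{DPS} in characteristic $0$.

\begin{corollary}
\label{cor:resonance}
In case \ref{main-a}, the resonance varieties $\mathcal{R}^i_s$ of
$H^*(X;\overline{\F}_p)$ with $i\le q$ are unions of coordinate subspaces, all with
respect to the same basis of $H^1(X;\F_p)$.
\end{corollary}

Part \eqref{main2} of the theorem, together with Lemma \ref{lem:toric}, also gives the
following.

\begin{corollary}
\label{cor:degree-one}
Let $X$ be a finite complex such that $H^*(X;\F_p)$ is generated in degree one. If
$p=2$, assume that $H_1(X;\Z)$ has no $2$-torsion. Then $X$ is formal over $\F_p$ if and
only if $C^*(X;\F_p)$ is quasi-isomorphic to the cochain algebra of a toric complex.
\end{corollary}

\begin{remark}
\label{rem:two}
Some hypothesis is needed when $p=2$. The normalized mod $2$ cochain algebra of the group
$\Z/2$ is a polynomial ring with zero differential. This group is therefore formal over
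$\F_2$, although its class of degree one has nonzero square. We do not classify the
$1$-formal groups over $\F_2$ whose abelianization has $2$-torsion.
\end{remark}

\subsection{Right-angled Artin groups}
\label{subsec:groups}

For a finitely generated group $G$ and a field $\kk$, let
$\kk[[G]]=\varprojlim\kk G/I^r$, where $I$ is the augmentation ideal. Formality of
pro-$p$ groups is studied in relation to this algebra in \cite{ProP}. In the next
theorem, the equivalence of \eqref{gp2} and \eqref{gp3} is standard, and we include a
proof for completeness. The new implication is the one from \eqref{gp1} to \eqref{gp2}.

\begin{theorem}
\label{thm:groups}
Let $G$ be a finitely generated group, and let $\kk$ be a field of characteristic $p>0$.
If $p=2$, assume that $G_{\mathrm{ab}}$ has no $2$-torsion. The following are equivalent.
\begin{enumerate}
\item \label{gp1} $G$ is $1$-formal over $\kk$.
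\item \label{gp2} $C^*(G;\kk)$ is $1$-equivalent to $C^*(G_\Gamma;\kk)$, for some finite
graph $\Gamma$.
\item \label{gp3} $\kk[[G]]\cong\kk[[G_\Gamma]]$ as $\kk$-algebras, for some finite
graph $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume \eqref{gp1}, and take the basis from Theorem \ref{thm:main} with $q=1$. Let
$\Gamma$ be the graph in which $i$ and $j$ are adjacent when $e_ie_j\ne0$, and let $K$
be its clique complex. By part \eqref{main2} of that theorem, the natural map
$\kk\langle K\rangle\to H^*(G;\kk)$ is a $1$-quasi-isomorphism. By
Lemma \ref{lem:toric}, the dga $\kk\langle K\rangle$ is $1$-equivalent to
$C^*(G_\Gamma;\kk)$. This proves \eqref{gp2}. The same lemma shows that \eqref{gp2}
implies \eqref{gp1}.

Now suppose that finitely generated groups $G$ and $G'$ have $1$-equivalent cochain
algebras. We use the cochains of the bar construction. By \eqref{eq:mc}, the function
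$g\mapsto g-1$ is a twisting element of $C^*(G;\kk)$ with coefficients in
$\Lambda=\kk[[G]]$. Its linear part is an isomorphism $H_1(G;\kk)\to\fm/\fm^2$.
Transporting it as in Remark \ref{rem:noncomm} gives a homomorphism $G'\to 1+\fm$. The
induced map $\kk[[G']]\to\kk[[G]]$ is bijective on $\fm/\fm^2$, hence surjective. By
symmetry, there is also a surjection in the other direction. Comparing the dimensions of
the quotients by $\fm^r$ shows that both maps are isomorphisms.

Conversely, the continuous Hochschild cochain algebra
$\varinjlim_r\Hom((\Lambda/\fm^r)^{\otimes *},\kk)$ depends only on the algebra
$\Lambda$. The powers of $I$ are cofinal with the kernels of the maps $\kk G\to\kk P$,
where $P$ runs over the finite $p$-quotients of $G$. So this dga equals
$\varinjlim_P C^*(P;\kk)$. Its map to $C^*(G;\kk)$ is bijective on $H^0$ and $H^1$. It is
injective on $H^2$, because a central extension of $P$ by $\Z/p$ which splits over $G$
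splits over a finite $p$-quotient of $G$. Hence \eqref{gp3} implies \eqref{gp2}.
\end{proof}

\begin{question}
\label{quest:pro-p}
Under the conditions of Theorem \ref{thm:groups}, is the pro-$p$ completion of $G$
isomorphic to that of $G_\Gamma$? For arrangement groups, Corollary \ref{cor:arr-groups}
shows that $G$ itself is a right-angled Artin group.
\end{question}

\subsection{Closed manifolds}
\label{subsec:manifolds}

If the kernel of a linear form on $\bigwedge^d\F_p^n$ is spanned by monomials, then the
form is nonzero on at most one monomial. Theorem \ref{thm:main} thus has the following
consequence.

\begin{corollary}
\label{cor:manifold}
Let $X$ be a closed oriented $d$-manifold, $d\ge2$, such that $H_1(X;\Z)$ has no
$p$-torsion. If $X$ is $(d-1)$-formal over a field of characteristic $p$, then the
cup-product form $\bigwedge^dH^1(X;\F_p)\to\F_p$ is zero or decomposable. In particular,
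closed oriented surfaces of genus at least two, and the connected sums $T^d\#T^d$, are not
formal over any field of positive characteristic.
\end{corollary}

For K\"ahler manifolds, we can decide $1$-formality at all large primes.

\begin{theorem}
\label{thm:kahler}
Let $X$ be a compact K\"ahler manifold. If the cup product
$\bigwedge^2H^1(X;\Q)\to H^2(X;\Q)$ is injective, then $X$ is $1$-formal over $\F_p$ for
all but finitely many $p$. Otherwise, $X$ is $1$-formal over $\F_p$ for only finitely
many $p$.
\end{theorem}

\begin{proof}
Choose a map $X\to(S^1)^n$ inducing an isomorphism on $H^1(-;\Z)$. In the first case it
induces a $1$-quasi-isomorphism on mod $p$ cochains for almost all $p$, and
Lemma \ref{lem:toric} applies.

In the second case, let $N\ne0$ be the kernel of $\bigwedge^2H^1(X;\Z)\to H^2(X;\Q)$.
It is a direct summand, and for almost all $p$ the kernel of the mod $p$ cup product is
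$N\otimes\F_p$. Suppose $X$ is $1$-formal over $\F_p$ for infinitely many $p$. By
Theorem \ref{thm:main}, there is a sublattice $N'\subseteq\bigwedge^2\Z^n$ spanned by
monomials such that, for infinitely many $p$, some element of $\GL_n(\F_p)$ carries
$N\otimes\F_p$ onto $N'\otimes\F_p$. The transporter from $N$ to $N'$ is a scheme of
finite type over $\Z$ with points in infinitely many characteristics. It therefore has a
complex point. So $N\otimes\C$ is spanned by monomials in some basis $e_1,\dots,e_n$ of
$H^1(X;\C)$.

The resonance variety $\mathcal{R}^1_1$ of $H^*(X;\C)$ is then stable under the diagonal
torus. It has a component $W\ne0$, since $e_ie_j=0$ for some $i\ne j$. This component is a
coordinate subspace. On the other hand, every positive-dimensional component of
$\mathcal{R}^1_1$ for a compact K\"ahler manifold is the pullback of $H^1(\Sigma_g;\C)$
under a holomorphic map onto a curve of genus $g\ge2$. The cup product on such a component
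has one-dimensional image and is nondegenerate; see \cite[\S7]{DPS}.

The nonzero products $e_ie_j$ with $i<j$ are linearly independent. So exactly one of them
has both factors in $W$. The cup product on $W$ then has rank $2<2g$, a contradiction.
\end{proof}

\section{Hyperplane arrangements}
\label{sect:arr}

In this final section we determine which arrangement complements are $q$-formal. We refer
to Orlik and Terao \cite{OT} for background.

\subsection{Arboreal arrangements}
\label{subsec:arboreal}

Let $\A=\{H_0,\dots,H_n\}$ be a central arrangement in $\C^\ell$, with $H_i=\ker f_i$, and
let $M$ be its complement. We identify $\A$ with $\{0,\dots,n\}$. For $S\subseteq\A$, write
$\spn(S)$ for the span of the forms $f_i$ with $i\in S$. The \emph{rank} of $S$ is
$\dim\spn(S)$, and its \emph{closure} is $\cl(S)=\{i:f_i\in\spn(S)\}$. A \emph{flat} is a
set equal to its closure, and a \emph{circuit} is a minimal dependent set. A flat is
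\emph{connected} if any two of its elements lie in a circuit contained in the flat. The
closure of a circuit is connected.

\begin{definition}
\label{def:arboreal}
The arrangement $\A$ is \emph{$r$-arboreal} if there is a tree with vertex set $\A$ in
which every connected flat of rank at most $r$ spans a subtree. It is \emph{arboreal} if
this holds with no bound on the rank.
\end{definition}

The ring $H^*(M;\Z)$ is torsion-free and isomorphic to the Orlik--Solomon algebra
$\OS(\A)=E/I$. Here $E$ is the exterior algebra on generators $\omega_0,\dots,\omega_n$,
with the graded derivation $\partial$ given by $\partial\omega_i=1$. The ideal $I$ is
generated by the elements $\partial\omega_C$, where $C$ runs over the circuits.

We use three standard facts, valid over any field \cite[Chapter 3]{OT}. First, $\partial$
descends to $\OS(\A)$. Second, the Orlik--Solomon algebra of a subarrangement embeds in
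$\OS(\A)$. Third, for each $i$ there is a linear residue map from $\OS(\A)$ to the algebra
of the arrangement induced on $H_i$. For $i\notin S$, it sends $\omega_S$ to $0$, and it
sends $\omega_i\omega_S$ to the product of the generators attached to the hyperplanes
$H_s\cap H_i$ with $s\in S$.

\subsection{From monomial relations to trees}
\label{subsec:to-trees}

In this subsection we work over $\F_p$. For $S\subseteq\A$, let $L_S\subseteq E^1$ be the
span of the differences $\omega_i-\omega_j$ with $i,j\in S$.

\begin{lemma}
\label{lem:derivation}
Let $\theta$ be a derivation of $E$ of degree zero which preserves $I^s$ for all $s\le r$.
Then $\theta(L_F)\subseteq L_F$ for every connected flat $F$ of rank at most $r$.
\end{lemma}

\begin{proof}
The space $L_F$ is the sum of the spaces $L_C$, over the circuits $C\subseteq F$. Let
$C=\{c_0,\dots,c_s\}$ be such a circuit, so that $2\le s\le r$. Put
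$u_a=\omega_{c_a}-\omega_{c_0}$ for $1\le a\le s$, and let $w_a$ be the product of the
$u_b$ with $b\ne a$. Since $u_1\cdots u_s=\partial\omega_C\in I^s$, we have
\begin{equation}
\label{eq:theta}
\sum_{a=1}^s(-1)^{a-1}\theta(u_a)\,w_a=0\quad\text{in }\OS(\A).
\end{equation}
The algebra of the subarrangement $C$ has no relations in degree $s-1$. Hence
$w_1,\dots,w_s$ are linearly independent in $\OS(\A)$.

Let $i\notin F$. Then $C$ induces a circuit of the same size on $H_i$, so the images of the
$w_a$ are independent there as well. Taking the residue of \eqref{eq:theta} along $H_i$
shows that $\omega_i$ has coefficient zero in each $\theta(u_a)$. Next, apply $\partial$ to
\eqref{eq:theta}. Since $\partial w_a=0$, we get $\partial\theta(u_a)=0$. Thus
$\theta(u_a)\in L_F$.
\end{proof}

\begin{proposition}
\label{prop:to-tree}
Suppose $E^1$ has a basis in which $I^s$ is spanned by monomials for all $s\le r$. Then $\A$
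is $r$-arboreal.
\end{proposition}

\begin{proof}
The coordinate projections of $E^1$ extend to derivations which preserve these $I^s$. By
Lemma \ref{lem:derivation}, the space $L_F$ is spanned by basis vectors, for each connected
flat $F$ of rank at most $r$. Let $b_1,\dots,b_m$ be the basis vectors that lie in at least
one such $L_F$.

The coefficients of $b_a$ in the basis $\omega_0,\dots,\omega_n$ add up to zero. So $b_a$ is
a linear combination of differences $\omega_i-\omega_j$, with $i$ and $j$ in its support.
Expanding the nonzero product $b_1\cdots b_m$ in $E$, we find one such difference $\rho_a$ for
each $a$ such that $\rho_1\cdots\rho_m\ne0$. Viewed as edges on the vertex set $\A$, the
$\rho_a$ form a forest.

If $b_a\in L_F$, then both ends of $\rho_a$ lie in $F$. The forest thus has
$\dim L_F=\abs{F}-1$ edges inside $F$, and these edges connect $F$. Any spanning tree
containing the forest has the required property.
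\end{proof}

\subsection{From trees to toric complexes}
\label{subsec:to-toric}

Suppose $\A$ is arboreal. Root the tree at $0$, and number its vertices so that each $j>0$
has its parent $\pi(j)<j$. If $i<j$, the path from $j$ to $i$ passes through $\pi(j)$.
Therefore, for every circuit $C$,
\begin{equation}
\label{eq:parent}
i,j\in C\ \text{ and }\ i<j\quad\Longrightarrow\quad \pi(j)\in\cl(C).
\end{equation}
Let $K$ be the reduced broken-circuit complex for this ordering. Its faces are the sets
$\sigma\subseteq\{1,\dots,n\}$ such that $f_i\notin\spn\{s\in\sigma:s>i\}$ for all
$0\le i\le n$.

\begin{theorem}
\label{thm:toric}
If $\A$ is arboreal, then $M\simeq T_K\times S^1$.
\end{theorem}

\begin{proof}
For $0\le j\le n$, let $K_j$ be the set of faces of $K$ contained in $\{j+1,\dots,n\}$. For
any $\sigma\subseteq\{j+1,\dots,n\}$, put
\[
U_j(\sigma)=\{v\in\C^\ell : f_0(v)=1,\ f_i(v)\ne0\text{ for }i\le j,\
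f_s(v)=0\text{ for }s\in\sigma\}.
\]
Define
\[
Y_j=\bigcup_{\sigma\in K_j}U_j(\sigma)\times T^\sigma\ \subseteq\ \C^\ell\times(S^1)^n .
\]
This space is built by attaching the pieces $U_j(\sigma)\times[0,1]^\sigma$ along
$U_j(\sigma)\times\partial[0,1]^\sigma$, in order of increasing $\abs{\sigma}$. For spaces
built in this way, compatible weak equivalences between the first factors induce a weak
equivalence, by the gluing lemma.

For $\sigma\in K$, the set $U_0(\sigma)$ is a nonempty affine space. Hence $Y_0\simeq T_K$. We
also have $M\cong Y_n\times\C^*$. It remains to show that $Y_j$ and $Y_{j-1}$ are weakly
equivalent for $1\le j\le n$.

Consider the space and the function
\[
Z=\bigcup_{\sigma\in K_j}U_{j-1}(\sigma)\times T^\sigma,\qquad
z=f_j/f_{\pi(j)}\colon Z\to\C .
\]
For $P\subseteq\C$, write $Z_P=z^{-1}(P)$, and put $Z_0=z^{-1}(0)$. For $\sigma\in K_j$, the
set $U_{j-1}(\sigma\cup\{j\})$ is nonempty exactly when $\sigma\cup\{j\}\in K$. Consequently,
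\begin{equation}
\label{eq:yj}
Y_j=Z_{\C^*},\qquad Y_{j-1}=Z\cup_{Z_0}(Z_0\times S^1).
\end{equation}

We claim there is a finite set $\Sigma\subset\C^*$ such that each map
$z\colon U_{j-1}(\sigma)\to\C$, with $\sigma\in K_j$, is a locally trivial fibration over
$\C\setminus\Sigma$. The fiber may be empty. The point of the claim is that $0\notin\Sigma$.

To prove it, put $g_c=f_j-cf_{\pi(j)}$, and let $S\subseteq\{0,\dots,j-1\}$. Suppose
$f_j\in\spn(\sigma\cup S)$. Then some circuit contained in $\sigma\cup S\cup\{j\}$ contains
$j$. It meets $S$, because $f_j\notin\spn(\sigma)$. By \eqref{eq:parent}, we get
$f_{\pi(j)}\in\spn(\sigma\cup S)$, and so $g_c\in\spn(\sigma\cup S)$ for all $c$. If instead
$f_j\notin\spn(\sigma\cup S)$, then $g_c\in\spn(\sigma\cup S)$ for at most one value of $c$,
and that value is nonzero. Let $\Sigma$ consist of these values, for all $\sigma$ and $S$.

The fiber over $c$ is the complement of the zero sets of $f_0,\dots,f_{j-1}$ in the projective
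space defined by $g_c=0$ and $f_s=0$ for $s\in\sigma$. For $c\notin\Sigma$, the dimension of
this projective space, and of each intersection of those zero sets in it, is independent of
$c$. Local triviality follows from Thom's first isotopy lemma, as in Randell's lattice-isotopy
theorem \cite{Randell}. This proves the claim.

Choose a closed ray $\gamma$ starting at $0$ and missing $\Sigma$. Let $N$ be an open
$\varepsilon$-neighborhood of $\gamma$ which also misses $\Sigma$. Both $N$ and
$N\setminus\gamma$ are contractible, and all the fibrations above are trivial over $N$. By the
gluing lemma, the map
\begin{equation}
\label{eq:trivial}
Z_P\to Z_N\times P,\qquad w\mapsto(w,z(w)),
\end{equation}
is a weak equivalence whenever $P\subseteq N$ is open or is a point. In particular, the
inclusions of $Z_0$ and of $Z_{N\setminus\gamma}$ in $Z_N$ are weak equivalences. Now $Z$ is the
union of the open sets $Z_{\C\setminus\gamma}$ and $Z_N$, which meet in $Z_{N\setminus\gamma}$.
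Hence $Z_{\C\setminus\gamma}\to Z$ is a weak equivalence.

Identify $S^1$ with a small circle about $0$, based at a point $c\notin\gamma$. We obtain a
commutative diagram in which all vertical maps are weak equivalences,
\[
\begin{array}{ccccc}
Z_{\C\setminus\gamma}&\longleftarrow&Z_{N\setminus\gamma}&\longrightarrow&Z_{N\setminus\{0\}}\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
Z&\longleftarrow&Z_N\times(N\setminus\gamma)&\longrightarrow&Z_N\times(N\setminus\{0\})\\[2pt]
\big\uparrow&&\big\uparrow&&\big\uparrow\\[2pt]
Z&\longleftarrow&Z_0\times\{c\}&\longrightarrow&Z_0\times S^1 .
\end{array}
\]
By \eqref{eq:yj}, the homotopy pushout of the top row is $Y_j$, and that of the bottom row is
$Y_{j-1}$. This completes the proof.
\end{proof}

\subsection{The classification}
\label{subsec:classification}

We can now put the two halves together. For $q=\infty$, ``$(q+1)$-arboreal'' means arboreal.

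\begin{theorem}
\label{thm:arr}
Let $\A$ be a central complex arrangement with complement $M$, and let $1\le q\le\infty$. The
following are equivalent.
\begin{enumerate}
\item \label{ar1} $M$ is $q$-formal over $\Z$.
\item \label{ar2} $M$ is $q$-formal over some field of positive characteristic.
\item \label{ar3} $M$ is $q$-formal over every field.
\item \label{ar4} $\A$ is $(q+1)$-arboreal.
\end{enumerate}
For $q=\infty$, these conditions hold if and only if $M$ is homotopy equivalent to a toric
complex.
\end{theorem}

\begin{proof}
Assume \eqref{ar1} or \eqref{ar2}. The ring $H^*(M;\Z)$ is torsion-free and generated in degree
one. So in either case the algebra $B$ of Theorem \ref{thm:main} is the mod $p$ Orlik--Solomon
algebra, truncated above degree $q+1$. That theorem and Proposition \ref{prop:to-tree} give
\eqref{ar4}.

Assume \eqref{ar4}. If the rank of $\A$ is at most $q+2$, then every flat other than $\A$ has
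rank at most $q+1$, and so $\A$ is arboreal. By Theorem \ref{thm:toric}, the space $M$ is homotopy
equivalent to the toric complex of the cone on $K$. Lemma \ref{lem:toric} gives \eqref{ar1} and
\eqref{ar3}. This also proves the last assertion.

If the rank exceeds $q+2$, let $\A'$ be the arrangement induced on a generic linear subspace of
dimension $q+2$, and let $M'$ be its complement. It has the same flats of rank at most $q+1$ as
$\A$. So $M'$ is formal over $\Z$ and over every field, by the case just treated. By the
Lefschetz-type theorem of Hamm and L\^e \cite{HL}, the inclusion $M'\to M$ is $(q+1)$-connected.
It thus induces a $q$-quasi-isomorphism on cochains, and we again get \eqref{ar1} and \eqref{ar3}.

Clearly, \eqref{ar3} implies \eqref{ar2}.
\end{proof}

\begin{corollary}
\label{cor:arr-groups}
The group $\pi_1(M)$ is $1$-formal over $\Z$, or over a field of positive characteristic, if and
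only if it is a direct product of free groups.
\end{corollary}

\begin{proof}
A finitely generated product of free groups is a right-angled Artin group, hence $1$-formal.
Conversely, suppose $\A$ is $2$-arboreal. After passing to a generic section if needed, we may
assume it is arboreal. Then $\pi_1(M)=\Z\times G_\Gamma$, where $\Gamma$ is the $1$-skeleton of
$K$.

Two vertices of $\Gamma$ are non-adjacent exactly when both lie in $F\setminus\{\min F\}$, for
some connected flat $F$ of rank two. If $j$ lies in this set, then $\pi(j)\in F$, and so
$F=\cl\{j,\pi(j)\}$. These sets are therefore pairwise disjoint. Hence $\Gamma$ is a complete
multipartite graph, and $G_\Gamma$ is a product of free groups.
\end{proof}

It follows that $\pi_1(M)$ is a product of free groups if and only if $\A$ is $2$-arboreal. This
recovers the combinatorial characterization due to Fan \cite{Fan} and to Eliyahu, Liberman,
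Schaps, and Teicher \cite{ELST}.

\subsection{Examples}
\label{subsec:examples}

We close with three illustrations of the criterion.

\begin{example}
\label{ex:nc}
Let $\A$ be the cone on an affine arrangement with normal crossings, and let $H_0$ be the
hyperplane at infinity. The closure of every circuit contains $H_0$. So $\A$ is arboreal, the
tree being the star centered at $H_0$, and $M$ is formal over $\Z$. For arrangements in general
position, $T_K$ is a skeleton of a torus, and Theorem \ref{thm:toric} is Hattori's
theorem \cite{Hattori}.
\end{example}

\begin{example}
\label{ex:braid}
The braid arrangement on four or more strands contains six hyperplanes which form four flats of
rank two and size three. A tree would need two edges inside each of these flats, and no edge lies
in two of them. A forest on six vertices cannot have eight edges. So the complement is not
$1$-formal over $\Z$ or over any $\F_p$. Its non-formality over $\F_2$ and over $\Z$ is
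Salvatore's theorem \cite{Salvatore}.
\end{example}

\begin{example}
\label{ex:theta}
For $m\ge2$, consider the graph consisting of three paths of lengths $2$, $2$, and $m$ with the
same endpoints. Let $\A$ be its graphic arrangement, whose hyperplanes correspond to the edges.
The circuits are the three cycles. They are flats, of ranks $3$, $m+1$, and $m+1$. Any two of
them meet, but no edge lies in all three.

Pairwise intersecting subtrees of a tree have a common vertex, so $\A$ is not $(m+1)$-arboreal.
It is $m$-arboreal, since at most one cycle has rank at most $m$. Hence $M$ is $q$-formal over
$\Z$ or over $\F_p$ exactly when $q<m$. Thus every degree of partial formality occurs among
complexified real arrangements with abelian fundamental group.
\end{example}

\end{document}
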